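\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,enumitem}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}

\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}\newcommand{\cc}{\mathbf c}
\newcommand{\dd}{\mathbf d}\newcommand{\ee}{\mathbf e}\newcommand{\bg}{\mathbf g}
\newcommand{\hh}{\mathbf h}\newcommand{\mm}{\mathbf m}\newcommand{\qq}{\mathbf q}
\newcommand{\rr}{\mathbf r}\newcommand{\bss}{\mathbf s}\newcommand{\uu}{\mathbf u}
\newcommand{\bv}{\mathbf v}\newcommand{\ww}{\mathbf w}\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}\newcommand{\zz}{\mathbf z}\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\G}{\mathcal G}\newcommand{\V}{\mathcal V}\newcommand{\So}{\mathcal S_*}
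\newcommand{\E}{\mathbb E}\newcommand{\Ev}{\mathcal E}\newcommand{\OO}{\mathcal O}
\newcommand{\lin}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{$\ell_1$-Regularized PageRank in Time Nearly Linear\\ in the Volume of the Solution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Local graph clustering methods look for a cluster near a set of seed nodes, at a cost that should be governed by the cluster alone. Fountoulakis, Roosta-Khorasani, Shun, Cheng and Mahoney cast one such method as the $\ell_1$-regularized PageRank problem. They solved it in time proportional to the volume of the optimal support, divided by a strong convexity parameter that can be of the order of the teleportation parameter $\alpha$. Here we remove that parameter. We give a Las Vegas algorithm that solves the problem to high accuracy, on any weighted undirected graph and for any seed distribution, in time linear in the number of edges at the optimal support, up to polylogarithmic factors. On unweighted graphs it computes a $\rho$-approximate PageRank vector of a seed node in expected time $\OO(\rho^{-1}\polylog(1/\rho))$ for every $\alpha$. This improves the recent bound $\rho^{-1-o(1)}$ of Li, Xu, Yang and Zhou and answers a question of Cui, Wei and Yang. The main tool is a local exploration procedure that builds long walks by repeatedly joining shorter ones through random matchings.
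\end{abstract}

\section{Introduction}
\label{sec:intro}
When a graph is too large to be processed as a whole, one can still hope to find a good cluster around a few given nodes by reading only the nearby part of it. The Approximate Personalized PageRank (APPR) algorithm of Andersen, Chung and Lang~\cite{ACL06} is the standard way to do so. With teleportation parameter $\alpha$ and tolerance $\rho$, it returns a vector whose support has volume $\OO(1/\rho)$, and it takes time $\OO(1/(\alpha\rho))$.

Fountoulakis et al.~\cite{FRSCM19} showed that the guarantee of APPR follows from the optimality conditions of a convex problem, $\ell_1$-regularized PageRank. Let $\So$ be the support of its solution, and let $N_*$ count the nodes of $\So$ together with the entries of their adjacency lists. Their main theorem \cite[Theorem 3]{FRSCM19} states that iterative shrinkage-thresholding (ISTA) reaches accuracy $\epsilon$ in time
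\begin{equation}\label{eq:old}
\OO\left(\frac{N_*}{\mu}\log\frac{2}{\epsilon^2\rho^2\alpha^2 d_{\min}}\right),\qquad \mu=\alpha+\frac{1-\alpha}{4}H(\So)^2 ,
\end{equation}
where $d_{\min}$ is the least degree and $H(\So)$ is the least conductance of a subset of $\So$. The factor $1/\mu$ is large when $\alpha$ is small and $\So$ contains a good cluster, which is the case of interest. Later work reduced this factor, traded it for a power of $|\So|$, or replaced $N_*$ by a function of $1/\rho$. \emph{Our objective is to remove it at only polylogarithmic cost.}

Our contributions are as follows. Theorem~\ref{thm:main} shows that, after one pass over the seed vector, the termination criterion of \cite{FRSCM19} can be met in expected time
\begin{equation}\label{eq:new}
\OO\left(N_*\polylog\frac{N_*}{\epsilon\rho\alpha d_{\min}}\right).
\end{equation}
The edge weights and the seed distribution are arbitrary, $N_*$ need not be known, and the output is always correct and supported in $\So$. The bound is optimal up to the logarithmic factors.

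The closest earlier result is the $\rho^{-1-o(1)}$ algorithm of Li, Xu, Yang and Zhou~\cite{LXYZ26} for approximate PageRank with one seed on an unweighted graph. In that setting $N_*=\OO(1/\rho)$, and $N_*$ can be far smaller. Corollary~\ref{cor:unweighted} gives the bound $\OO(\rho^{-1}\polylog(1/\rho))$ there, with no dependence on $\alpha$, which settles the open problem posed in~\cite{CWY26}. The corollary also gives a strongly local, nearly linear time algorithm for $\ell_2$-norm flow diffusion on unweighted graphs. Such an algorithm was asked for in~\cite{CPW21}.

Section~\ref{sec:notation} fixes notation and the model of computation. Section~\ref{sec:background} reviews earlier work and explains our approach. Section~\ref{sec:variational} studies the variational problem restricted to a known set of nodes. Section~\ref{sec:algorithm} shows how to find the right set and proves the running time. Section~\ref{sec:conclusion} concludes.

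\section{Notation and assumptions}
\label{sec:notation}
Vectors are bold, $\xx(i)$ is a coordinate of $\xx$, and $\xx_+$ is its positive part. Inequalities, minima and square roots of vectors are entrywise. We write $\ee$ for the all-ones vector, $\ee_i$ for a coordinate vector, $\|\xx\|_H^2=\lin{\xx,H\xx}$, and $H_S$ for a principal submatrix. A vector supported on $S$ is identified with its restriction to $S$. By $\polylog t$ we mean $\log^c(2+t)$ for an absolute constant $c$.

The graph $\G$ has node set $\V$. It is finite and undirected, with positive edge weights and no self-loops or isolated nodes. Its adjacency matrix is $A$, its weighted degrees $d_i$ form the vector $\dd$, $D=\diag(\dd)$, and $\vol(S)=\sum_{i\in S}d_i$. Let $n_i$ be one plus the number of neighbors of $i$, and let $\size(S)=\sum_{i\in S}n_i$. This is the quantity $|S|+\widehat{\vol}(S)$ of~\cite{FRSCM19}.

Given a probability vector $\bss$, $\alpha\in(0,1)$ and $\rho>0$, put
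\[
Q=D^{-1/2}\Big(\alpha D+\frac{1-\alpha}{2}(D-A)\Big)D^{-1/2},\qquad
f(\qq)=\frac12\lin{\qq,Q\qq}-\alpha\lin{\bss,D^{-1/2}\qq}.
\]
The $\ell_1$-regularized PageRank problem is to minimize $\psi(\qq)=\rho\alpha\|D^{1/2}\qq\|_1+f(\qq)$. We denote its minimizer by $\qq_*$, and set $\So=\supp(\qq_*)$ and $N_*=2+\size(\So)$. For $\epsilon\in(0,1)$, the output of the algorithm of \cite{FRSCM19} satisfies
\begin{equation}\label{eq:stop}
\qq\ge0,\qquad \supp(\qq)\subseteq\So,\qquad -(1+\epsilon)\rho\alpha\,\dd^{1/2}\le\nabla f(\qq)\le0 .
\end{equation}
For such a $\qq$, the vector $D^{1/2}\qq$ is a $(1+\epsilon)\rho$-approximate PageRank vector in the sense of~\cite{ACL06}.

We count arithmetic operations and random draws at unit cost. For a node $i$ we can read $d_i$, $n_i$, $\bss(i)$, or an entry of its weighted adjacency list in constant time. We are given a list of $\supp(\bss)$ and a positive lower bound $d_{\min}$ on the degrees, which is $1$ for unweighted graphs. We assume $\rho d_{\min}\le1$, since otherwise $\qq_*=0$, and write
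\[
\lambda:=\alpha\rho d_{\min}\le\alpha .
\]

\section{Background and Motivation}
\label{sec:background}
In this section $\widetilde\OO$ hides logarithmic factors, and the quoted bounds are for unweighted graphs. Fountoulakis and Yang~\cite{FY22} asked whether the bound $\widetilde\OO(1/(\alpha\rho))$ implied by \eqref{eq:old} can be improved to $\widetilde\OO(1/(\sqrt\alpha\rho))$. The difficulties of doing so by classical acceleration are studied in~\cite{FM26}. Mart\'inez-Rubio, Wirth and Pokutta~\cite{MWP23} obtained the dependence $1/\sqrt\alpha$ at the price of a factor $|\So|$, by solving problems restricted to a growing set of nodes. Wei and Yang~\cite{WY26} combined such an active set with fast linear solvers and obtained $\widetilde\OO(1/\rho^2)$. Cui, Wei and Yang~\cite{CWY26} and Zhou~\cite{Zhou26} then answered the question of \cite{FY22} affirmatively. In terms of the support, \cite{CWY26} gives $\widetilde\OO(\vol(\So)/\sqrt\alpha+|\So|\vol(\So))$. Most recently, Li et al.~\cite{LXYZ26} reached $\rho^{-1-o(1)}$ for approximate PageRank by a recursion on active sets, in a model where linear solves are exact.

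The obstacle for active-set methods is already visible on a path. A solve on the current set reveals only the next node at each end, so the number of solves is linear in $|\So|$. To get by with polylogarithmically many solves, we must explore far beyond the current boundary between them.

A natural way to explore is to release random walkers from the residual and let each one stop at the first new node it meets. This is internal diffusion limited aggregation~\cite{LBG92}, which Li and Yang~\cite{LY26} used to find candidate supports in nearly quadratic time. The walks are too long to simulate step by step. We build each long walk from two shorter ones, joined by a random matching at the middle node, and let all walkers share the pieces. The construction is a lazily evaluated, degree-preserving relative of repeated squaring~\cite{PS14} and of the derandomized square~\cite{RV05,MRSV17}.

The shared walks are not true random walks, and the set that they discover depends on them. We deal with both issues by averaging. The \emph{expected} occupation of the fully explored walks turns out to be a vector of low energy, and this vector certifies that the next solve makes progress. The proof uses effective resistances and matrix martingales in the manner of Kyng and Sachdeva~\cite{KS16}, and a variance bound modeled on that of Kipnis and Varadhan~\cite{KV86}.

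Besides the classical fact that effective resistance is a metric, we use two published results.

\begin{fact}[Spielman and Teng~\cite{ST14}]\label{fact:solver}
Let $H$ be symmetric and diagonally dominant, with $k$ non-zeros. Suppose that $\lambda I\preceq H\preceq\kappa I$ and $\|\bv\|_2\le\kappa$, where $\kappa\ge1$. For $\xi\in(0,1)$, a vector within Euclidean distance $\xi$ of $H^{-1}\bv$ can be found in expected time $\OO(k\polylog(k\kappa/(\lambda\xi)))$.
\end{fact}
The answer can be taken to be always correct, by repeating the solver until the residual has norm at most $\lambda\xi$.

\begin{fact}[Matrix Freedman inequality~\cite{Tropp11}]\label{fact:freedman}
Let $X_1,X_2,\dots$ be a finite martingale difference sequence of symmetric $k\times k$ matrices. Suppose that, almost surely, $\|X_t\|\le a$ and $\|\sum_t\E[X_t^2\mid\text{past}]\|\le v$. Then
$\Pr(\|\sum_tX_t\|\ge\delta)\le2k\exp\big(-\frac{\delta^2/2}{v+a\delta/3}\big)$ for all $\delta>0$.
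\end{fact}

\section{Variational Formulation}
\label{sec:variational}
Taking absolute values does not increase $\psi$, so $\qq_*\ge0$. Substitute $\qq=\rho D^{1/2}\xx$ and put
\[
M=\rho\Big(\alpha D+\frac{1-\alpha}2(D-A)\Big),\qquad \bb=\alpha(\bss-\rho\dd).
\]
Then $D^{1/2}\nabla f(\qq)=M\xx-\alpha\bss$, and the problem becomes
\begin{equation}\label{eq:obstacle}
\boxed{\ \text{minimize}\quad\varphi(\xx):=\tfrac12\lin{\xx,M\xx}-\lin{\bb,\xx}\quad\text{over }\xx\ge0,\ }
\end{equation}
with $\psi(\qq)=\rho\varphi(\xx)$. Its solution $\xx_*$ satisfies $M\xx_*\ge\bb$, with equality on $\So$. The vector $\alpha\bss-M\xx_*$ is non-negative, equals $\alpha\rho\dd$ on $\So$, and has sum at most $\alpha$. This gives the bound $\vol(\So)\le1/\rho$ of \cite[Theorem 2]{FRSCM19}.

Add a \emph{ground} node $\bot$, joined to each $i$ by an edge of conductance $\alpha\rho d_i$, and give each edge $ij$ of $\G$ conductance $\rho(1-\alpha)A_{ij}/2$. Node $i$ now has $n_i$ edges, and $\|\xx\|_M^2$ is the sum over edges of conductance times squared difference, with $\xx(\bot)=0$. In particular, applying a $1$-Lipschitz function that fixes $0$ to every coordinate does not increase $\|\xx\|_M$.

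Row $i$ of $M$ has sum $\alpha\rho d_i$ and absolute sum $\rho d_i$. Call $i$ \emph{admissible} if $\rho d_i\le1$. All nodes of $\So$ are admissible, and for any set $U$ of admissible nodes
\begin{equation}\label{eq:scale}
\lambda I\preceq M_U\preceq I,\qquad M_U\ee\ge\lambda\ee,\qquad |\bb(i)|<1\quad(i\in U).
\end{equation}

We will often use the \emph{comparison principle}: if $(M\xx)(i)\le(M\yy)(i)$ wherever $\xx(i)>\yy(i)$, then $\xx\le\yy$. Indeed, the off-diagonal entries of $M$ are non-positive, so $\uu=(\xx-\yy)_+$ satisfies $\|\uu\|_M^2\le\lin{\uu,M(\xx-\yy)}\le0$. The same holds for $M_U$ plus a non-negative diagonal matrix. Hence the matrix $G_W$, defined as $M_W^{-1}$ padded with zeros, is entrywise non-negative.

For $U\subseteq\V$, let $\xx^U$ solve \eqref{eq:obstacle} among vectors supported on $U$, and call $\rr^U=(\bb-M\xx^U)_+$ its \emph{excess}. For $\uu$ supported on $\So$ and $W\subseteq\So$, define
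\[
\Phi(\uu)=\lin{\uu,G_{\So}\uu},\qquad \Pi_W\uu=\text{the restriction of }\uu-MG_W\uu\text{ to }\So .
\]
The map $\Pi_W$ sweeps mass out of $W$. The next lemma says that enlarging $U$ does at least as well as sweeping. Monotonicity statements like (i) are also the basis of \cite{MWP23,WY26}.

\begin{lemma}\label{lem:sweep}
Let $U\subseteq U'$ and $W=U'\cap\So$.
\begin{enumerate}[label=(\roman*),nosep]
\item $\xx^U\le\xx^{U'}\le\xx_*$, and $\rr^U$ is supported on $\So\setminus U$.
\item $\|\xx_*-\xx^U\|_\infty\le\|\rr^U\|_1/\lambda$ and $\rr^{U'}\le\Pi_W\rr^U$.
\item If $\uu\ge0$, then $\Pi_W\uu\ge0$, $\|\Pi_W\uu\|_1\le\|\uu\|_1$ and $\Phi(\Pi_W\uu)=\Phi(\uu)-\lin{\uu,G_W\uu}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $M\xx^U=\bb$ on $\supp(\xx^U)$ and $M\xx^{U'}\ge\bb$ on $U'$. Comparison gives $\xx^U\le\xx^{U'}$, and $\xx_*=\xx^{\V}$. The excess vanishes on $U$ by optimality. At $i\notin\So$ both $\xx^U$ and $\xx_*$ vanish, so $(M\xx^U)(i)\ge(M\xx_*)(i)\ge\bb(i)$.

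(ii) On $W\supseteq\supp(\xx^{U'})$ we have $M(\xx^U+G_W\rr^U)=M\xx^U+\rr^U\ge\bb$. Comparison gives $\xx^{U'}-\xx^U\le G_W\rr^U$. Taking $U'=\V$ and using \eqref{eq:scale} proves the first claim. At $i\in\So\setminus W$ both sides of this inequality vanish, so $(\bb-M\xx^{U'})(i)\le(\rr^U-MG_W\rr^U)(i)$. Together with (i) and the non-negativity in (iii), this proves the second claim.

(iii) The vector $\Pi_W\uu$ is zero on $W$ and at least $\uu$ on $\So\setminus W$. Its sum is $\|\uu\|_1-\lin{M_{\So}\ee,G_W\uu}\le\|\uu\|_1$. Finally, $\Phi(\Pi_W\uu)=\|G_{\So}\uu-G_W\uu\|_M^2$, and we expand the square.
\end{proof}

Next we need to compute $\xx^U$ for a given $U$. A nearly linear time algorithm for problems of this type is due to Chen, Peng and Wang~\cite{CPW21}; see \cite{LST26} for recent work on related $M$-matrix problems. We include a short argument from Fact~\ref{fact:solver}, which makes the dependence on the weights explicit. It enforces a box constraint by reweighting, as in~\cite{CKMST11,EV19}.

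\begin{lemma}\label{lem:restricted}
For a set $U$ of admissible nodes and $\eta\in(0,1)$, a vector $\tilde\xx$ supported on $U$ with $\|\tilde\xx-\xx^U\|_1\le\eta$ can be computed in expected time $\OO(\size(U)\polylog(\size(U)/(\lambda\eta)))$.
\end{lemma}
\begin{proof}
Restrict all vectors and matrices to $U$. Let $k=|U|\ge1$ and $T=2+\lceil\log_2k\rceil$, and let $\zeta>0$ be small. We maintain $\xx\ge\zeta\ee$ with $\bg:=M\xx-\bb>0$, starting from $\xx=\ee/\lambda$. Put $\Gamma=\lin{\bg,\xx}$ and $E=\varphi(\xx)-\varphi(\xx^U)$. By convexity, $0\le E\le\lin{\bg,\xx-\xx^U}\le\Gamma$.

One step is as follows. Set $\cc(i)=\bg(i)/\xx(i)+\Gamma/(k\xx(i)^2)$ and $\mathcal I=U$, and write $C=\diag(\cc)$. Repeat the following until $\mathcal I$ is empty:
\begin{enumerate}[label=(\alph*),nosep]
\item compute $\tilde\ww$ with $\|\tilde\ww-\ww\|_\infty\le\lambda\zeta$, where $\ww=(M+C)^{-1}\bg$;
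\item remove from $\mathcal I$ every $i$ with $\tilde\ww(i)\le\xx(i)+\lambda\zeta$, and double $\cc(i)$ for the remaining $i\in\mathcal I$.
\end{enumerate}
Then move to $\xx'=\xx-\tilde\ww+4\zeta\ee$.

In every repetition,
\[
P:=\|\ww\|_C^2\le\lin{\bg,(M+C)^{-1}\bg}\le\lin{\bg,C^{-1}\bg}\le\Gamma .
\]
A node whose weight is about to be doubled has $\ww(i)>\xx(i)$, so $\cc(i)\xx(i)^2<\Gamma$. Its weight was also doubled in all earlier repetitions. Hence at most $\lceil\log_2k\rceil$ repetitions double any weight. Each of them adds at most $\Gamma$ to $\|\xx\|_C^2$, which starts at $2\Gamma$. At the end, therefore, $\|\xx\|_C^2\le T\Gamma$.

By comparison, $\ww$ is non-negative and decreases as $\cc$ grows, so the final $\ww$ is at most $\xx+2\lambda\zeta\ee$. Write $\xx'=\xx-\ww+\bv$. Then $3\zeta\ee\le\bv\le5\zeta\ee$, and $M\bv\ge3\lambda\zeta\ee$ by \eqref{eq:scale} and the bound on absolute row sums. So $\xx'\ge\zeta\ee$ and $\bg'=C\ww+M\bv>0$, as required.

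During the first $1/(5\zeta)$ steps we have $\xx'\le2\ee/\lambda$, and thus $0\le C\ww\le\bg'\le3\ee/\lambda$. Also $\varphi(\xx)-\varphi(\xx-\ww)=P+\frac12\|\ww\|_M^2\ge P$. Therefore
\begin{align*}
E'&\le E-P+\lin{\bg',\bv}\le E-P+15k\zeta/\lambda,\\
\Gamma'&\le\lin{C\ww,\xx}+\lin{C\ww,\bv}+\lin{M\bv,\xx'}\le\sqrt{PT\Gamma}+25k\zeta/\lambda .
\end{align*}
Since $\sqrt{PT\Gamma}\le\Gamma/2+TP/2$ and $E\le\Gamma$, we obtain
\[
\Gamma'+TE'\le\Big(1-\frac1{4T}\Big)(\Gamma+TE)+\frac{40Tk\zeta}\lambda .
\]
Initially $\Gamma\le2k/\lambda^2$. Take $\zeta$ to be a sufficiently large constant power of $\lambda\eta/(2k)$. After $\OO(T\log(2k/(\lambda\eta)))$ steps we have $E\le\lambda\eta^2/(2k)$, and strong convexity gives $\|\xx-\xx^U\|_1\le\eta$. Each step makes at most $T$ solves. Since $\cc(i)\le T\Gamma/\zeta^2$, Fact~\ref{fact:solver} gives the stated time.
\end{proof}

\section{Algorithm}
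\label{sec:algorithm}
It remains to find a small set $U$ with small excess. Let $N\ge2$ be an integer guess for $N_*$. Let $J$ be the least positive integer with $2^J\ge64JN/\lambda$, so that $J=\OO(\log(N/\lambda))$, and put
\begin{equation}\label{eq:param}
\delta=\frac1{16J},\qquad \nu=C_0J^4,\qquad B=\frac{8\nu}\delta,
\end{equation}
where $C_0$ is a sufficiently large even absolute constant. The \emph{class} of an edge of conductance $c$, including an edge to $\bot$, is the least integer $j\ge1$ with $2^jc\ge1$. For an edge at an admissible node we have $c\le1$, and so $c/2\le2^{-j}\le c$.

We define a random family of walks at levels $j=0,\dots,J$. Each node $i\in\V$ has $Bn_i+1$ \emph{ports} at level $0$. At level $j\ge1$ it keeps its old ports and receives $\nu$ \emph{new} ones for each incident edge of class $j$. The number of ports at $i$ is thus always odd and between $Bn_i$ and $2Bn_i$. We write $i(p)$ for the node of a port $p$. Independently for each node and each $j<J$, let $\pi_j$ act on the level-$j$ ports of that node as a uniformly random involution with exactly one fixed point. Then $\pi_jp$ is uniform over all level-$j$ ports at $i(p)$.

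Each level-$j$ port $p$ has a walk $\omega_j(p)$ starting at $i(p)$. Unless this walk ends at $\bot$, the port also has a \emph{mate} $\sigma_jp$, which is a level-$j$ port at the last node of the walk.
\begin{itemize}[nosep]
\item At level $0$ the walk has no edges, and $\sigma_0p=p$.
\item The walk of a new port is its edge. Its mate is the corresponding new port at the other end.
\item Let $p$ be a level-$j$ port. If $\omega_j(p)$ ends at $\bot$, then $\omega_{j+1}(p)=\omega_j(p)$. Otherwise put $p^+=\pi_j\sigma_jp$, let $\omega_{j+1}(p)$ be $\omega_j(p)$ followed by $\omega_j(p^+)$, and let $\sigma_{j+1}p=\sigma_jp^+$ when the latter exists.
\end{itemize}
By induction, $\sigma_j$ is an involution on its domain, and $\omega_j(\sigma_jp)$ is the reversal of $\omega_j(p)$.

Algorithm~\ref{alg:explore} evaluates this family lazily. Each node is \emph{closed} or \emph{open}. A particle repeatedly extends its walk at a random end, until it meets a closed node or $\bot$. It uses the routine $\textsc{Trace}(j,p)$, which returns $\sigma_jp$ as follows. If the answer is stored, or $j=0$, return it. If $p$ is new at level $j$, look at the other end of its edge. The particle \emph{stops} there if that end is closed or is $\bot$, and otherwise the mate is returned. In all other cases return $\textsc{Trace}(j-1,\pi_{j-1}\textsc{Trace}(j-1,p))$. Every returned value is stored. When a particle stops, all its pending calls and remaining steps are abandoned.

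\begin{algorithm}[htb]
\caption{$\textsc{Explore}(\bmu)$, for a probability vector $\bmu$}\label{alg:explore}
\begin{algorithmic}[1]
\STATE \textbf{Initialize}: all nodes are closed and nothing is stored. As soon as $n_i$ particles have stopped at node $i$, open it: read its edges, create its ports and draw its involutions.
\FOR{each of $N/\delta^2$ particles in turn}
\STATE Draw $i$ from $\bmu$. If $i$ is closed, the particle stops at $i$.
\STATE Let $p_0$ be a uniformly random level-$0$ port at $i$.
\FOR{$j=0,\dots,J-1$}
\STATE With probability $1/2$ (\emph{forward}), set $p_{j+1}=p_j$ and call $\textsc{Trace}(j+1,p_j)$.
\STATE Otherwise (\emph{backward}), set $p_{j+1}=\textsc{Trace}(j,\pi_jp_j)$.
\ENDFOR
\ENDFOR
\STATE \textbf{return} the set of open nodes
\end{algorithmic}
\end{algorithm}

After either move, $\omega_{j+1}(p_{j+1})$ contains $\omega_j(p_j)$. Algorithm~\ref{alg:main} alternates exploration with restricted solves.

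\begin{algorithm}[htb]
\caption{Local solver for $\ell_1$-regularized PageRank}\label{alg:main}
\begin{algorithmic}[1]
\STATE \textbf{Initialize}: $\tau=\epsilon\alpha\lambda/6$
\FOR{$N=2,4,8,\dots$}
\STATE Set the parameters \eqref{eq:param}, $U=\emptyset$, $\eta=\delta^2\tau/2$ and $k_{\max}=1+5\delta^{-11}\lceil\log_2(2/\tau)\rceil$.
\FOR{$k_{\max}$ rounds}
\STATE Compute $\tilde\xx$ with $\|\tilde\xx-\xx^U\|_1\le\eta$ by Lemma~\ref{lem:restricted}, and set $\tilde\rr=(\bb-M\tilde\xx)_+$.
\STATE If $\|\tilde\rr\|_1\le\tau$, \textbf{return} $\qq=\rho D^{1/2}(\tilde\xx-\tfrac12\epsilon\alpha\ee)_+$.
\STATE Run $\textsc{Explore}(\tilde\rr/\|\tilde\rr\|_1)$ independently $\lceil\delta^{-2}\ln(10Nk_{\max})\rceil$ times.
\STATE Add to $U$ all admissible nodes returned by these runs.
\ENDFOR
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:cost}
Algorithm~\ref{alg:explore} returns a set $O$ with $\size(O)\le N/\delta^2$. Apart from sampling from $\bmu$, it takes time $NJ^{\OO(1)}$.
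\end{lemma}
\begin{proof}
Opening $i$ consumes $n_i$ particles, which gives the first claim. So there are $\OO(JBN/\delta^2)$ pairs $(j,p)$ at open nodes. A call of \textsc{Trace} that is not answered from storage either returns, which happens once per pair, or is abandoned, which happens at most $J+1$ times per particle. Each call makes at most two further calls. Search trees give access to nodes, edges and stored values in logarithmic time.
\end{proof}

We now show that the exploration is effective inside \emph{every} fixed small set. Fix a non-empty set $S$ of admissible nodes with $\size(S)\le N$. For the analysis, all involutions are drawn in advance, and we consider only ports at nodes of $S$. A level-$j$ port $p$ is \emph{good} if $\omega_j(p)$ stays in $S$, and \emph{bad} otherwise. Let $\zz_p\in\mathbb R^S$ be the coordinate vector of the last node of $\omega_j(p)$ if $p$ is good, and zero if $p$ is bad. The level will be clear from the context. Summing over level-$j$ ports, put
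\[
\Delta_j=\sum_p\ee_{i(p)}\ee_{i(p)}^T,\qquad Z_j=\sum_p\ee_{i(p)}\zz_p^T,\qquad L_j=\Delta_j-Z_j .
\]
Since $\sigma_j$ is an involution on good ports, $Z_j$ is symmetric and
\begin{equation}\label{eq:L}
\|\yy\|_{L_j}^2=\frac12\sum_{p\text{ good}}\lin{\yy,\ee_{i(p)}-\zz_p}^2+\sum_{p\text{ bad}}\lin{\yy,\ee_{i(p)}-\zz_p}^2 .
\end{equation}
Thus $L_j$ is the Laplacian of a network in which everything outside $S$ is grounded. Let $R_j$ be the Laplacian, grounded in the same way, of the edges of classes $l>j$, with conductances $\nu2^{j-l}$. These are at most $\nu/2$, so $R_j\preceq\nu\diag(n_i)\preceq\frac\delta8\Delta_j$. Define
\[
K_j=L_j+R_j,\qquad K_j'=2K_j-L_j\Delta_j^{-1}L_j=\Delta_j-Z_j\Delta_j^{-1}Z_j+2R_j .
\]
As $L_0=0$, we have $\frac\nu2M_S\preceq K_0\preceq\nu M_S$.

The new ports of level $j+1$ contribute exactly $2R_j-R_{j+1}$ to $L_{j+1}$. Substituting $q=\sigma_jp$ for the old good ports gives
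\begin{equation}\label{eq:next}
K_{j+1}=\Delta_j-\sum_q\zz_q\zz_{\pi_jq}^T+2R_j ,
\end{equation}
where the sum and the vectors refer to level $j$. Write $\E_j$ for expectation over $\pi_j$ given the lower levels. Then $\E_jK_{j+1}=K_j'\preceq2K_j$, and hence
\begin{equation}\label{eq:mean}
\E L_j\preceq\E K_j\preceq2^j\nu M_S .
\end{equation}
Let $\Ev_j$ be the event that $(1-\delta)K_l'\preceq K_{l+1}\preceq(1+\delta)K_l'$ for all $l<j$.

\begin{lemma}\label{lem:spectral}
We have $\Pr(\Ev_J)\ge1-\delta^2$. For $j<J$, the following hold on $\Ev_j$.
\begin{enumerate}[label=(\roman*),nosep]
\item $0\prec K_j\preceq\frac32\Delta_j$ and $K_j'\succ0$.
\item $\|(I+Z_j\Delta_j^{-1})\uu\|^2_{(K_j')^{-1}}\le2(1+\delta)\|\uu\|^2_{K_j^{-1}}$ for all $\uu$.
\item If $\uu$ is a difference of two vectors in $\{\ee_i\}\cup\{\zz_p:i(p)=i\}$, for some $i\in S$, then $\|\uu\|^2_{(K_j')^{-1}}\le2/\nu$.
\end{enumerate}
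\end{lemma}
\begin{proof}
We use induction on $j$. The bounds on $K_j$ hold for $K_0=R_0$. For $j\ge1$ they follow from $\Ev_j$ and $0\prec K'_{j-1}\preceq(1+\delta/4)\Delta_{j-1}$. Now drop the index $j$. For any $\yy$ let $\bv=\Delta^{-1}L\yy$. From $L\preceq\frac32\Delta$ and $R\preceq\frac\delta8\Delta$ we get
\begin{align*}
2\|\yy-\bv/2\|_L^2&=2\|\yy\|_L^2-2\|\bv\|_\Delta^2+\tfrac12\|\bv\|_L^2\le2\|\yy\|_L^2-\tfrac54\|\bv\|_\Delta^2,\\
2\|\yy-\bv/2\|_R^2&\le2(1+\delta)\|\yy\|_R^2+\tfrac12(1+\delta^{-1})\|\bv\|_R^2\le2(1+\delta)\|\yy\|_R^2+\tfrac18\|\bv\|_\Delta^2 .
\end{align*}
Add these, and note that $2\|\yy\|_L^2-\|\bv\|_\Delta^2\ge0$. The result is
\begin{equation}\label{eq:key}
2\|\yy-\bv/2\|_K^2+\tfrac18\|\bv\|_\Delta^2\le(1+\delta)\lin{\yy,K'\yy}.
\end{equation}
This shows that $K'\succ0$. It also gives (ii), because $\lin{(I+Z\Delta^{-1})\uu,\yy}=2\lin{\uu,\yy-\bv/2}$. Applying Cauchy--Schwarz and \eqref{eq:key} to $\lin{\uu,\yy}=\lin{\uu,\yy-\bv/2}+\frac12\lin{\uu,\bv}$ gives
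\begin{equation}\label{eq:dual}
\|\uu\|^2_{(K')^{-1}}\le(1+\delta)\big(\tfrac12\|\uu\|^2_{K^{-1}}+2\|\uu\|^2_{\Delta^{-1}}\big).
\end{equation}

For (iii), let $\varrho_j=\max_p\|\ee_{i(p)}-\zz_p\|^2_{K_j^{-1}}$. This is a maximum of effective resistances, and $\varrho_0=0$. For $\uu$ as in (iii), the triangle inequality for resistances gives $\|\uu\|^2_{K^{-1}}\le2\varrho_j$. So \eqref{eq:dual} gives $\|\uu\|^2_{(K')^{-1}}\le(1+\delta)(\varrho_j+4/B)$.

At level $j+1$, the vector $\ee_{i(p)}-\zz_p$ of an old port is such a $\uu$. It is unchanged if $p$ was bad, and it equals the level-$j$ vector $\zz_{\sigma_jp}-\zz_{p^+}$ if $p$ was good. A new port lies on an edge of conductance $\nu$. On $\Ev_{j+1}$, therefore,
\[
\varrho_{j+1}\le\max\{1/\nu,\ (1+3\delta)(\varrho_j+4/B)\}.
\]
It follows that $(1+\delta)(\varrho_j+4/B)\le(1+3\delta)^J(1/\nu+4J/B)\le2/\nu$ on $\Ev_j$, for $j<J$. This proves (iii).

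It remains to bound the probability that $\Ev_{j+1}$ fails, given lower levels for which $\Ev_j$ holds. Put $\hat\zz_p=(K')^{-1/2}\zz_p$. Let $Y_i$ be the sum of $(\hat\zz_p-\hat\zz_q)(\hat\zz_p-\hat\zz_q)^T$ over the pairs $\{p,q\}$ matched by $\pi_j$ at $i$. By \eqref{eq:next} and $\sum_p\zz_p\zz_p^T\preceq\Delta$,
\[
(K')^{-1/2}K_{j+1}(K')^{-1/2}-I=\sum_i(Y_i-\E_jY_i),\qquad \sum_i\E_jY_i\preceq I .
\]
Reveal $\pi_j$ node by node, each time matching a uniformly random pair from the set $P$ of remaining ports. If $|P|=k$, each pair in $P$ is eventually matched with probability $1/k$. So the expected remaining contribution is $C(P)=\sum_{p\in P}(\hat\zz_p-\bar\zz_P)(\hat\zz_p-\bar\zz_P)^T$, where $\bar\zz_P$ is the mean of the $\hat\zz_p$ over $P$. For $P'=P\setminus\{p,q\}$, the decomposition of variance reads
\[
C(P)=C(P')+X'+X'',\qquad X'=\tfrac12(\hat\zz_p-\hat\zz_q)(\hat\zz_p-\hat\zz_q)^T,\qquad X''=\tfrac{2(k-2)}k\uu\uu^T,
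\]
with $\uu=\bar\zz_{\{p,q\}}-\bar\zz_{P'}$. In particular $C(P)\preceq\E_jY_i$ throughout.

The martingale difference is $X=2X'+C(P')-C(P)=X'-X''$. By (iii), $\|X'\|\le1/\nu$ and $\|X''\|\le4/\nu$, so $\|X\|\le4/\nu$. Both $X'$ and $X''$ have conditional mean $C(P)/(k-1)$. Since $X^2\preceq2(X')^2+2(X'')^2$, the conditional mean of $X^2$ is at most $\frac{10}{\nu(k-1)}\E_jY_i$. The total variance is thus at most $10\ln(2BN)/\nu$. By Fact~\ref{fact:freedman}, the failure probability is at most
\[
2N\exp\Big(-\frac{\delta^2\nu}{24\ln(2BN)}\Big).
\]
As $N\le2^J$, this is at most $\delta^2/J$ when $C_0$ is large. Summing over $j$ completes the proof.
\end{proof}

Next we record where the walks spend their time. Define $\ba_j(p)\in\mathbb R^S$ by $\ba_0(p)=\Delta_0^{-1}\ee_{i(p)}$, by $\ba_j(p)=0$ for a new port, and for a level-$j$ port by
\[
\ba_{j+1}(p)=\begin{cases}\ba_j(p)+\ba_j(p^+)&\text{if $p$ is good at level $j$,}\\ \ba_j(p)&\text{otherwise.}\end{cases}
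\]
Coordinate $i$ of $\ba_j(p)$ vanishes unless $\omega_j(p)$ visits $i$. Call a particle \emph{free} if it moves as in Algorithm~\ref{alg:explore} with all nodes open. A free particle reaches an old good port $p$ of level $j+1$ either forward from $p$ or backward from $p^+$. Hence, given the involutions, every good level-$j$ port satisfies
\begin{equation}\label{eq:prob}
2^{-j}\ba_j(p)(i)=\Pr(\text{a free particle started at $i$ has }p_j=p).
\end{equation}

\begin{lemma}\label{lem:variance}
For every fixed $\bv\in\mathbb R^S$ and every $j\le J$,
\[
\E\Big[1_{\Ev_j}\sum_p\lin{\bv,\ba_j(p)}^2\Big]\le2\delta^{-2}\,2^j\,\|\bv\|^2_{K_0^{-1}} .
\]
\end{lemma}
\begin{proof}
Let $F_j(p)=\lin{\bv,\ba_j(p)}$ and $\mm_j=\sum_pF_j(p)\ee_{i(p)}$. Then $\mm_0=\bv$ and $\|F_0\|_2^2=\|\bv\|^2_{\Delta_0^{-1}}$. Condition on lower levels for which $\Ev_j$ holds.

The map $p\mapsto p^+$ is injective on good ports, and $\E_jF_j(p^+)$ is the average of $F_j$ at the node of $\sigma_jp$. By Cauchy--Schwarz and Lemma~\ref{lem:spectral}(i),
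\begin{equation}\label{eq:F}
\E_j\|F_{j+1}\|_2^2\le2\|F_j\|_2^2+2\|F_j\|_2\|\mm_j\|_{\Delta_j^{-1}}\le2(1+\delta)\|F_j\|_2^2+\frac3{4\delta}\|\mm_j\|^2_{K_j^{-1}} .
\end{equation}

Let $t_q$ be $F_j(q)$ minus the average of $F_j$ at $i(q)$. These numbers sum to zero at each node, so
\[
\mm_{j+1}=\mm_j+\sum_qF_j(\pi_jq)\zz_q=(I+Z_j\Delta_j^{-1})\mm_j+\sum_i\ \sum_{q:\,i(q)=i}t_{\pi_jq}(\zz_q-\ee_i).
\]
The inner sums are independent and have mean zero. Consider a node with $k$ ports, and two distinct ports $p,q$ there. With probability $1/k$ they are matched to each other. Otherwise, given $\pi_jp$, the port $\pi_jq$ is uniform among its $k-2$ possible values. Since the $t$'s at the node sum to zero, this gives
\[
\E_j[t_{\pi_jp}t_{\pi_jq}]=\frac{t_pt_q}k-\frac1{k(k-2)}\sum_{l\ne p,q}t_l^2 .
\]
Including the terms $p=q$, we get $\sum_{p,q}|\E_j[t_{\pi_jp}t_{\pi_jq}]|\le3\sum_lt_l^2$ at each node. Parts (ii) and (iii) of Lemma~\ref{lem:spectral}, with $2/\nu\le\delta^3$, now give
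\begin{equation}\label{eq:m}
\E_j\|\mm_{j+1}\|^2_{(K_j')^{-1}}\le2(1+\delta)\|\mm_j\|^2_{K_j^{-1}}+3\delta^3\|F_j\|_2^2 .
\end{equation}

Put $V_j=2^{-j}\E\big[1_{\Ev_j}\big(\|\mm_j\|^2_{K_j^{-1}}+\delta^2\|F_j\|_2^2\big)\big]$. On $\Ev_{j+1}\subseteq\Ev_j$ we have $K_{j+1}^{-1}\preceq(1-\delta)^{-1}(K_j')^{-1}$. So \eqref{eq:F}, \eqref{eq:m} and $\delta\le1/16$ imply $V_{j+1}\le(1+3\delta)V_j$. Therefore $V_j\le e^{3/16}(1+\frac32\delta^2)\|\bv\|^2_{K_0^{-1}}\le2\|\bv\|^2_{K_0^{-1}}$.
\end{proof}

The following theorem is the central step. Any test vector on $S$ can be replaced, at polylogarithmic cost, by one that lives on nodes the exploration is likely to find.

\begin{theorem}\label{thm:explore}
Let $W$ be the set of nodes of $S$ that $\textsc{Explore}(\bmu)$ opens with probability at least $\delta^2$. Let $\rr\ge0$ and $0\le\hh\le\ee$ be supported on $S$, with
\[
\|\rr\|_1\le1,\qquad\|(\rr-\bmu)_+\|_1\le\delta^2,\qquad\lin{\rr,\hh}\ge\delta .
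\]
Then there is a vector $\yy$ supported on $W$ with $\lin{\rr,\yy}\ge\delta^2$ and $\|\yy\|_M^2\le20\delta^{-6}\|\hh\|_M^2$.
\end{theorem}
\begin{proof}
Define the \emph{load} of a good level-$j$ port by $w_j(p)=2^{-j}\lin{\rr,\ba_j(p)}$. By \eqref{eq:prob}, the loads at each level sum to at most $1$.

\emph{Step 1: at some level, the load is concentrated.} Let $H_j=\sum_{p\text{ good}}w_j(p)\hh(i(p))$ for $j\le J$, and $H_{J+1}=0$. In other words, we start free particles with mass $\rr$, and give a particle the value $\hh(i(p_j))$ while its walk stays in $S$ and the value $0$ afterwards. Since $H_0=\lin{\rr,\hh}\ge\delta\ge8(J+1)\delta^2$, there is a level $j\le J$ with $\E[H_j-H_{j+1}]\ge8\delta^2$. Fix this $j$.

Given the involutions, let $c(p)\le1$ be the expected loss of value in the next move of a particle at the good port $p$. Then $H_j-H_{j+1}=\sum_pw_j(p)c(p)$. We claim that
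\begin{equation}\label{eq:loss}
\E\sum_{p\text{ good}}c(p)^2\le5\cdot2^j\nu\|\hh\|_M^2 .
\end{equation}
Suppose first that $j<J$, and write $\partial(p)=\lin{\hh,\ee_{i(p)}-\zz_p}$. A backward move loses $\partial(\pi_jp)$. A forward move loses nothing if $p^+$ is good, and otherwise loses $\hh(i(p))=\partial(p)+\partial(p^+)$. By \eqref{eq:L}, $\sum c(p)^2\le\frac94\sum\partial(p)^2\le\frac92\|\hh\|_{L_j}^2$, and \eqref{eq:mean} gives the claim. If $j=J$, then $c(p)=\hh(i(p))$ and the sum is at most $2BN\|\hh\|_M^2/\lambda$. The claim then follows from the choice of $J$.

Call a good level-$j$ port \emph{heavy} if its load exceeds
\[
\theta:=\frac{\delta^4}{5\cdot2^j\nu\|\hh\|_M^2}.
\]
There are at most $1/\theta$ heavy ports. The other good ports have $\sum w_j(p)^2\le\theta$. By Cauchy--Schwarz and \eqref{eq:loss}, they contribute at most $\delta^2$ to $\E[H_j-H_{j+1}]$. So the expected total load of the heavy ports is at least $7\delta^2$.

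\emph{Step 2: most of the load is on explored walks.} Given the involutions and a set $O$ of nodes, let $\beta(O)$ be the probability that a free particle drawn from $\bmu$ reaches a good level-$j$ port whose walk is not contained in $O$. This decreases as $O$ grows. If $O$ is the current open set, such a particle stops at a node of $S$ in Algorithm~\ref{alg:explore}.

Each particle's own random choices are independent of the involutions and of the earlier particles. So each particle stops in $S$ with probability at least $\E\beta(O_{\rm end})$, where $O_{\rm end}$ is the final open set. At most $\size(S)\le N$ of the $N/\delta^2$ particles stop in $S$. Hence $\E\beta(O_{\rm end})\le\delta^2$. Since $\|(\rr-\bmu)_+\|_1\le\delta^2$, the expected load of the good ports whose walks leave $O_{\rm end}$ is at most $2\delta^2$.

\emph{Step 3: averaging.} If $\Ev_j$ holds, let $\mathcal P$ be the set of heavy ports whose walks lie in $O_{\rm end}$. Otherwise let $\mathcal P=\emptyset$. Define the deterministic vector
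\[
\bar\yy=\E\sum_{p\in\mathcal P}2^{-j}\ba_j(p).
\]
By Steps 1 and 2 and Lemma~\ref{lem:spectral}, $\lin{\rr,\bar\yy}\ge7\delta^2-2\delta^2-\delta^2=4\delta^2$. For any fixed $\bv$, Cauchy--Schwarz, $|\mathcal P|\le1/\theta$ and Lemma~\ref{lem:variance} give
\[
\lin{\bv,\bar\yy}^2\le\frac{4^{-j}}\theta\,\E\Big[1_{\Ev_j}\sum_p\lin{\bv,\ba_j(p)}^2\Big]\le10\delta^{-6}\nu\|\hh\|_M^2\|\bv\|^2_{K_0^{-1}} .
\]
This holds however $\mathcal P$ depends on the walks. Taking $\bv=K_0\bar\yy$ and using $K_0\succeq\frac\nu2M_S$, we get $\|\bar\yy\|_M^2\le20\delta^{-6}\|\hh\|_M^2$.

Finally, $\sum_{p\in\mathcal P}2^{-j}\ba_j(p)(i)$ is at most $1$ by \eqref{eq:prob}, and it vanishes unless $i\in O_{\rm end}$. So $\bar\yy(i)<\delta^2$ for $i\notin W$. The vector $\yy=(\bar\yy-\delta^2\ee)_+$ is therefore supported on $W$. It satisfies $\|\yy\|_M\le\|\bar\yy\|_M$ and $\lin{\rr,\yy}\ge3\delta^2$.
\end{proof}

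We apply this with $S=\So$, assuming $N\ge N_*$. The columns of $M$ indexed by $U$ have absolute sum at most $1$, so in every round of Algorithm~\ref{alg:main}
\begin{equation}\label{eq:rerr}
\|\tilde\rr-\rr^U\|_1\le\eta .
\end{equation}
If the round does not return, then $\rr^U\ne0$, and $\bmu=\tilde\rr/\|\tilde\rr\|_1$ is within $2\eta/\tau=\delta^2$ of $\rr^U/\|\rr^U\|_1$ in the $\ell_1$ norm. Call such a round \emph{successful} if the enlarged set $U$ contains the set $W$ of Theorem~\ref{thm:explore} for this $\bmu$.

\begin{theorem}\label{thm:halve}
Let $N\ge N_*$. Over the rounds for this $N$, the quantity $\|\rr^U\|_1$ never increases, and any $5\delta^{-11}$ consecutive successful rounds reduce it by at least half.
\end{theorem}
\begin{proof}
Monotonicity follows from Lemma~\ref{lem:sweep}. Let $m_0$ be the value of $\|\rr^U\|_1$ before these rounds. We follow a part $0\le\uu\le\rr^U$ of the excess, starting with $\uu=\rr^U$. We claim that, when a successful round takes $U$ to $U'$, there is $0\le\uu'\le\rr^{U'}$ satisfying one of
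\begin{align*}
\text{(a)}\quad&\Phi(\uu')\le\tfrac12\Phi(\uu),&&\|\rr^{U'}-\uu'\|_1\le\|\rr^U-\uu\|_1+\delta m_0;\\
\text{(b)}\quad&\Phi(\uu')\le(1-\delta^{10}/80)\Phi(\uu),&&\|\rr^{U'}-\uu'\|_1\le\|\rr^U-\uu\|_1 .
\end{align*}
Let $W'=U'\cap\So$. We will choose $0\le\bar\uu\le\uu$ and set $\uu'=\min\{\rr^{U'},\Pi_{W'}\bar\uu\}$. By Lemma~\ref{lem:sweep}, $\rr^{U'}-\uu'\le\Pi_{W'}(\rr^U-\bar\uu)$. Since $G_{\So}$ is entrywise non-negative, the same lemma gives
\[
\Phi(\uu')\le\Phi(\bar\uu)-\lin{\bar\uu,G_{W'}\bar\uu},\qquad\|\rr^{U'}-\uu'\|_1\le\|\rr^U-\bar\uu\|_1 .
\]
If $\uu=0$, this proves (b). Otherwise put $m=\|\rr^U\|_1\le m_0$, $\bg=G_{\So}\uu$ and $X=\{i:\bg(i)\ge\Phi(\uu)/(2m)\}$.

If $\uu$ has mass at most $\delta m$ on $X$, let $\bar\uu$ be $\uu$ with this mass removed. Then $\Phi(\bar\uu)\le\lin{\bar\uu,\bg}\le\Phi(\uu)/2$, which gives (a).

If not, take $\bar\uu=\uu$ and $\hh=\min\{\ee,2m\bg/\Phi(\uu)\}$. Then $\lin{\uu/m,\hh}\ge\delta$ and $\|\hh\|_M^2\le4m^2/\Phi(\uu)$. Theorem~\ref{thm:explore} with $\rr=\uu/m$ provides $\yy$ supported on $W\subseteq W'$, and by Cauchy--Schwarz
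\[
\lin{\uu,G_{W'}\uu}\ge\frac{\lin{\uu,\yy}^2}{\|\yy\|_M^2}\ge\frac{\delta^4m^2}{80\delta^{-6}m^2/\Phi(\uu)}=\frac{\delta^{10}}{80}\Phi(\uu).
\]
This gives (b) and proves the claim.

Initially $\Phi(\uu)\le m_0^2/\lambda$. Consider the first time at which $\Phi(\uu)\le2^{-J}m_0^2/\lambda$. It comes within $80J\delta^{-10}=5\delta^{-11}$ rounds, at most $J$ of which are of type (a). At that time $\|\rr^U-\uu\|_1\le J\delta m_0=m_0/16$, and
\[
\|\uu\|_1^2\le\lin{\ee,M_{\So}\ee}\,\Phi(\uu)\le N2^{-J}m_0^2/\lambda\le m_0^2/64 .
\]
Hence $\|\rr^U\|_1\le m_0/2$.
\end{proof}

We can now bound the total running time.

\begin{theorem}\label{thm:main}
For every weighted graph, seed distribution $\bss$ and parameters $\alpha,\rho,\epsilon$ as in Section~\ref{sec:notation}, Algorithm~\ref{alg:main} runs in expected time
\[
\OO\left(|\supp(\bss)|+N_*\polylog\frac{N_*}{\epsilon\rho\alpha d_{\min}}\right).
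\]
Its output always satisfies \eqref{eq:stop}, as well as
\[
0\le\qq_*-\qq\le\epsilon\alpha\rho\,\dd^{1/2}\qquad\text{and}\qquad\psi(\qq)-\psi(\qq_*)\le\tfrac12\epsilon^2\alpha^2\rho .
\]
\end{theorem}
\begin{proof}
Suppose that the algorithm returns. The bound \eqref{eq:rerr} holds for every $N$, so $\|\rr^U\|_1\le2\tau$. Lemma~\ref{lem:sweep}(ii) gives $\|\tilde\xx-\xx_*\|_\infty\le3\tau/\lambda=\epsilon\alpha/2$. Hence $\xx=(\tilde\xx-\frac12\epsilon\alpha\ee)_+$ satisfies $0\le\xx_*-\xx\le\epsilon\alpha\ee$. This is the stated bound on $\qq_*-\qq$, and it shows that $\supp(\qq)\subseteq\So$.

It also gives $|M\xx-M\xx_*|\le\epsilon\alpha\rho\dd$. Now $M\xx_*-\alpha\bss\ge-\alpha\rho\dd$, with equality on $\So$. So $M\xx-\alpha\bss$ is at least $-(1+\epsilon)\alpha\rho\dd$ everywhere and is non-positive on $\So$. It is non-positive outside $\So$ because $\xx$ vanishes there. This proves \eqref{eq:stop}. Since $\qq\ge0$ is supported on $\So$ and $Q\preceq I$, we have $\psi(\qq)-\psi(\qq_*)=\frac12\|\qq-\qq_*\|_Q^2\le\frac12(\epsilon\alpha\rho)^2\vol(\So)$, which gives the last inequality.

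For the running time, one pass over $\bss$ finds the nodes with $\bb(i)>0$. They lie in $\So$, by Lemma~\ref{lem:sweep}(i) with $U=\emptyset$. The vector $\tilde\rr$ is supported on these nodes, on $U$, and on the neighbors of $U$. For a given $N$, the numbers of rounds and of explorations are $\OO(\polylog(N/(\epsilon\lambda)))$. By Lemma~\ref{lem:cost}, $\size(U)=\OO(N\polylog(N/(\epsilon\lambda)))$ throughout. By Lemmas~\ref{lem:restricted} and~\ref{lem:cost}, the expected cost of this guess is $\OO(\bar N\polylog(\bar N/(\epsilon\lambda)))$, where $\bar N=\max\{N,N_*\}$.

Let $N\ge N_*$. Given the past, all the explorations of a round miss a fixed node of $W$ with probability at most $1/(10Nk_{\max})$. So, with probability at least $9/10$, every round for this $N$ either returns or is successful. In that case, unless the algorithm has already returned, Theorem~\ref{thm:halve} and $\|\rr^\emptyset\|_1\le1$ give $\|\rr^U\|_1\le\tau/2$ at the start of the last round. That round then returns, by \eqref{eq:rerr}.

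There are $\OO(\log N_*)$ guesses below $N_*$. The algorithm passes $t$ further guesses without returning with probability at most $10^{-t}$, and the next guess is at most $2^{t+1}N_*$. Summing over $t$ proves the bound.
\end{proof}

\begin{remark}
The linear dependence on $N_*$ is necessary, as a star shows (compare~\cite{LXYZ26}). Take $\alpha\le1/2$, put the seed at the center, and use $k<1/(8\rho)$ leaves. Each leaf has PageRank value $(1-\alpha)/(2k)>2\rho$. Since $M\ee=\alpha\rho\dd$, condition \eqref{eq:stop} forces $D^{1/2}\qq$ to be within $2\rho\dd$ of the PageRank vector. So every valid output has $\Omega(k)=\Omega(N_*)$ non-zeros.
\end{remark}

On unweighted graphs even the logarithmic dependence on $\alpha$ can be removed. Put $\gamma=2\alpha/(1-\alpha)$ and $\xx=\gamma\zz$. Then \eqref{eq:obstacle} is equivalent to minimizing
\[
\varphi_\gamma(\zz)=\tfrac12\lin{\zz,(D-A+\gamma D)\zz}-\lin{\bss/\rho-\dd,\zz}\qquad\text{over }\zz\ge0 .
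\]
The case $\gamma=0$ is the dual form of $\ell_2$-norm flow diffusion, with sources $\bss/\rho$ and sink capacities $\dd$ \cite{FWY20,CPW21}.

\begin{corollary}\label{cor:unweighted}
Let $\G$ be connected and unweighted. After one pass over $\bss$, the following hold.
\begin{enumerate}[label=(\roman*),nosep]
\item For every $\alpha\in(0,1)$, a vector satisfying \eqref{eq:stop} can be found in expected time $\OO((1+\vol(\So))\polylog(1/(\epsilon\rho)))$. In particular, a $\rho$-approximate PageRank vector with support volume at most $2/\rho$ can be found in expected time $\OO(\rho^{-1}\polylog(1/\rho))$.
\item Let $1/\rho<\vol(\V)$, and let $\zz_0\ge0$ minimize $\varphi_0$. For $\xi\in(0,1)$, a vector $\zz\ge0$ with $\varphi_0(\zz)\le\varphi_0(\zz_0)+\xi$ can be found in expected time $\OO((1+\vol(\supp\zz_0))\polylog(1/(\xi\rho)))$.
\end{enumerate}
\end{corollary}
\begin{proof}
By comparison, the minimizer $\zz_\gamma$ decreases as $\gamma\ge0$ grows. We also use the following observation. If $\zz\ge0$ has at most $1/\rho$ non-zeros and $(D-A)\zz\le\bss/\rho$, then $\max\zz-\min\zz\le\rho^{-2}$. Indeed, summing the inequality over a superlevel set shows that $\zz$ changes by at most $1/\rho$ along any edge, and every node is within $1/\rho$ edges of a minimum of $\zz$.

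(i) The gradient condition in \eqref{eq:stop} reads $0\le\bss/\rho-(D-A+\gamma D)\zz\le(1+\epsilon)\dd$. Let $\gamma_0=\epsilon\rho^2/2$. If $\gamma\ge\gamma_0$, use Theorem~\ref{thm:main} directly. Otherwise use it with $\gamma_0$ and $\epsilon/2$, for which the optimal support is contained in $\So$. Let $\zz$ be the result and $t=\min\zz$, which is zero unless the support is the whole graph. Then $\zz'=\zz+(\gamma_0/\gamma-1)t\ee$ has the same support, and
\[
(D-A+\gamma_0D)\zz-(D-A+\gamma D)\zz'=(\gamma_0-\gamma)D(\zz-t\ee).
\]
By the observation, the right side lies between $0$ and $\epsilon\dd/2$. So $\zz'$ satisfies the condition for $\gamma$. For the last claim of (i), use the parameters $\rho/2$ and $\epsilon=1/2$.

(ii) Since $1/\rho<\vol(\V)$, the vector $\zz_0$ has a zero coordinate. The vector $\bss/\rho-(D-A)\zz_0$ is non-negative, equals $\dd$ on $\supp(\zz_0)$, and sums to $1/\rho$. Hence $\vol(\supp\zz_0)\le1/\rho$, and $\|\zz_0\|_D^2\le\rho^{-5}$ by the observation. Apply Theorem~\ref{thm:main} with $\gamma=\xi\rho^5$ and $\epsilon=\xi\rho$. The running time is as claimed because $\zz_\gamma\le\zz_0$. The output satisfies $0\le\zz_\gamma-\zz\le\epsilon\ee/2$, so $\varphi_\gamma(\zz)-\varphi_\gamma(\zz_\gamma)\le\epsilon^2/(2\rho)\le\xi/2$. Therefore $\varphi_0(\zz)\le\varphi_\gamma(\zz)\le\varphi_\gamma(\zz_0)+\xi/2\le\varphi_0(\zz_0)+\xi$.
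\end{proof}

\section{Conclusion}
\label{sec:conclusion}
Up to logarithmic factors, solving the $\ell_1$-regularized PageRank problem of \cite{FRSCM19} costs no more than reading the adjacency lists of its optimal support. The result is a complexity bound in the unit-cost arithmetic model. The powers of the logarithm are large and have not been optimized, and we make no claim about practical performance. Unlike ISTA, the algorithm is randomized and reads some adjacency lists outside $\So$. We do not know whether the same bound can be achieved deterministically, or while reading only the lists of $\So$.

\begin{thebibliography}{99}\small
\bibitem{ACL06} R. Andersen, F. Chung, K. Lang. Local graph partitioning using PageRank vectors. FOCS (2006).
\bibitem{CPW21} L. Chen, R. Peng, D. Wang. $\ell_2$-norm flow diffusion in near-linear time. FOCS (2021). arXiv:2105.14629.
\bibitem{CKMST11} P. Christiano, J. Kelner, A. M\k{a}dry, D. Spielman, S.-H. Teng. Electrical flows, Laplacian systems, and faster approximation of maximum flow in undirected graphs. STOC (2011).
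\bibitem{CWY26} G. Cui, Z. Wei, M. Yang. Accelerating the local push primitive for PageRank computation. arXiv:2609.12076 (2026).
\bibitem{EV19} A. Ene, A. Vladu. Improved convergence for $\ell_1$ and $\ell_\infty$ regression via iteratively reweighted least squares. ICML (2019).
\bibitem{FM26} K. Fountoulakis, D. Mart\'inez-Rubio. Complexity of classical acceleration for $\ell_1$-regularized PageRank. arXiv:2602.21138 (2026).
\bibitem{FRSCM19} K. Fountoulakis, F. Roosta-Khorasani, J. Shun, X. Cheng, M. W. Mahoney. Variational perspective on local graph clustering. Math. Program. 174 (2019). arXiv:1602.01886.
\bibitem{FWY20} K. Fountoulakis, D. Wang, S. Yang. $p$-norm flow diffusion for local graph clustering. ICML (2020).
\bibitem{FY22} K. Fountoulakis, S. Yang. Open problem: Running time complexity of accelerated $\ell_1$-regularized PageRank. COLT (2022).
\bibitem{KV86} C. Kipnis, S. R. S. Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. Comm. Math. Phys. 104 (1986).
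\bibitem{KS16} R. Kyng, S. Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. FOCS (2016).
\bibitem{LBG92} G. Lawler, M. Bramson, D. Griffeath. Internal diffusion limited aggregation. Ann. Probab. 20 (1992).
\bibitem{LXYZ26} R.-H. Li, Q. Xu, Y. Yang, J. Zhou. Nearly optimal Personalized PageRank computation. arXiv:2610.06959 (2026).
\bibitem{LY26} R.-H. Li, Y. Yang. An $m+n^{3/2}$ algorithm for counting spanning trees by $\ell_1$-regularized resistance. arXiv:2609.03574 (2026).
\bibitem{LST26} C.-H. Liu, A. Sidford, T.-W. Tu. Near-optimal parallel $M$-matrix scaling. arXiv:2610.22302 (2026).
\bibitem{MWP23} D. Mart\'inez-Rubio, E. Wirth, S. Pokutta. Accelerated and sparse algorithms for approximate personalized PageRank and beyond. COLT (2023).
\bibitem{MRSV17} J. Murtagh, O. Reingold, A. Sidford, S. Vadhan. Derandomization beyond connectivity: undirected Laplacian systems in nearly logarithmic space. FOCS (2017).
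\bibitem{PS14} R. Peng, D. Spielman. An efficient parallel solver for SDD linear systems. STOC (2014).
\bibitem{RV05} E. Rozenman, S. Vadhan. Derandomized squaring of graphs. RANDOM (2005).
\bibitem{ST14} D. Spielman, S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. SIAM J. Matrix Anal. Appl. 35 (2014).
\bibitem{Tropp11} J. Tropp. Freedman's inequality for matrix martingales. Electron. Commun. Probab. 16 (2011).
\bibitem{WY26} Z. Wei, M. Yang. A simple active-set method for PageRank-based local graph clustering. arXiv:2608.16339 (2026).
\bibitem{Zhou26} B. Zhou. Accelerated local algorithms for personalized and regularized PageRank. arXiv:2609.14918 (2026).
\end{thebibliography}
\end{document}
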